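\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ov}{\overline}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\vspace{6pt}}
\newcommand{\bit}{\itshape\bfseries}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Periodic Rays of H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\CC^2 \to \CC^2$ be a dissipative H\'enon map whose Julia set is connected. We prove that every periodic external ray of $f$ lands at a saddle or semi-parabolic periodic point, and that every such point receives a finite, non-zero number of periodic rays. This is the Douady--Hubbard landing theorem in two variables. It requires neither hyperbolicity nor any bound on the Jacobian other than $|\det Df|<1$.
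\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The combinatorial theory of polynomial Julia sets rests on the landing theorem of Sullivan, Douady and Hubbard: when the Julia set is connected, all periodic external rays land, and their landing points are exactly the repelling and parabolic periodic points \cite{DH}, \cite[\S 18]{M}. In the 1990's Bedford and Smillie constructed external rays for complex H\'enon maps with connected Julia set and raised the question of when these rays land. They showed that almost every ray does \cite{BS6}, and that every ray does if the map is hyperbolic \cite{BS7}. Both results now have counterparts for disconnected Julia sets \cite{D,DL}, and there is a complete topological model for certain semi-parabolic maps of very small Jacobian \cite{RT}. Outside the hyperbolic and perturbative settings, the landing of periodic rays has to our knowledge remained open. \vs

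To formulate the problem, let $f$ be a {\bit H\'enon map} of degree $d \geq 2$, that is, a finite composition of maps $(x,y) \mapsto (y,Q(y)-ax)$ with $a \neq 0$ and $Q$ a polynomial of degree at least $2$. Its Jacobian is a constant $b$, and $f$ is {\bit dissipative} if $|b|<1$. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit, and put $K:=K^+ \cap K^-$, $J^\pm:=\partial K^\pm$ and $J:=J^+ \cap J^-$. If $f$ is dissipative and the Julia set $J$ is connected, then $J^- \sm K^+$ is laminated by conformal half-planes, and the external rays are the gradient lines of the Green's function $G^+$ on the leaves (see \S \ref{rays}). A ray $R$ is {\bit periodic} if $f^q(R)=R$ for some $q \geq 1$, and it {\bit lands} if it converges as $G^+ \to 0$. \vs

A non-attracting periodic point of a dissipative map has multipliers $\lambda,\mu$ with $|\mu|<1 \leq |\lambda|$. It is a {\bit saddle} if $|\lambda|>1$ and {\bit semi-parabolic} if $\lambda$ is a root of unity. Our result is the following \vs

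\noindent
{\bf Main Theorem.} {\itshape Let $f$ be a dissipative H\'enon map with connected Julia set.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item Every periodic external ray of $f$ lands at a saddle or semi-parabolic periodic point.
\item At every saddle or semi-parabolic periodic point of $f$, at least one and at most finitely many periodic external rays land.
\end{enumerate}} \vs

In particular, $f$ has only finitely many rays of any given period. The substance of the theorem is part (i). For saddles, part (ii) is essentially contained in \cite{BS6} (compare \cite{J}); we prove it for both kinds of points by the method of Eremenko and Levin \cite{EL}. Part (i) is a special case of a statement in which connectivity plays no role:

\begin{theorem}\label{curves}
Let $f$ be any dissipative H\'enon map, $S$ a connected Riemann surface and $\phi:S \to \CC^2$ a holomorphic map whose image lies in $K^-$ but not in $K$. Suppose $\phi(S)$ meets $f^q(\phi(S))$ for some $q \geq 1$. Then, as $n \to \infty$, the maps $f^{-qn} \circ \phi$ converge locally uniformly to a fixed point $p$ of $f^q$. Either $p$ is a saddle, or $1$ is an eigenvalue of $Df^q(p)$.
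\end{theorem}

Thus a periodic ray which runs along a Riemann surface in $K^-$ lands even if $J$ is disconnected, whether the ray is smooth or broken. Another consequence is that every non-constant periodic entire curve in $K^-$ lies in the unstable set of a saddle or semi-parabolic point. \vs

The condition $\phi(S) \not\subset K$ cannot be dropped. A Siegel disk, or one of the Herman rings constructed by Krikorian \cite{K}, is an invariant curve on which $f^{-n}$ has non-constant limits. The whole difficulty is to exclude such limits along a ray. In one variable they are excluded because the hyperbolic metric of the basin of infinity blows up at the boundary, and there is no analogue of this for a curve in $\CC^2$. Lyubich and Peters met a similar difficulty for forward orbits in Fatou components, and overcame it for $|b|<d^{-2}$ by means of Wiman's theorem \cite{LP}. Our argument is different. It is modeled on the classical fact that a dissipative saddle loop of a planar flow is attracting, so that it cannot be approached in backward time. We show that if the disks $f^{-n} \circ \phi$ had a non-constant limit, they would be exponentially attracted to $K$ in forward time, however long they linger near fixed points on the way. \vs

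The argument uses $|b|<1$ and the direction of time in an essential way. It says nothing about volume preserving maps, and it does not remove the bound on $b$ in \cite{LP}. Note also that periodicity refers to the ray itself. Each ray has an angle in a solenoid \cite[Theorem 3.2]{BS6}, and the rays of a given periodic angle are periodic provided there are finitely many of them. Whether this is always so is a separate question which we do not take up.

\section{Preliminaries}\label{sec:prelim}

Background on H\'enon maps can be found in \cite{BS1,FM,HO}. We recall what is needed about rays and unstable sets in \S\S \ref{green}--\ref{unst}, and prove the estimates behind Theorem~\ref{curves} in \S\S \ref{local}--\ref{shad}. \vs

\noindent
{\it Convention.} We write $|\cdot|$ for the Euclidean norm, $D(c,r)$ for the open disk in $\CC$ with center $c$ and radius $r$, and $\DD_r:=D(0,r)$. The right half-plane is $\HH$. Throughout, $f$ is a dissipative H\'enon map.

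\subsection{The Green's function}\label{green}

The sets $K^\pm$ are closed and invariant under $f^{\pm 1}$, and $K$ is compact and non-empty. The backward iterates of any compact subset of $K^-$ are uniformly bounded. Since $|b|<1$, the set $K^-$ has no interior, so $K^-=J^-$. Each iterate of $f$ has finitely many fixed points. The {\bit Green's function}
$$
G^+:=\lim_{n \to \infty} d^{-n} \log^+ |f^n|
$$
is continuous and plurisubharmonic, vanishes exactly on $K^+$, and satisfies $G^+ \circ f=d \, G^+$. Neither $K^\pm$ nor $G^+$ changes when $f$ is replaced by an iterate.

\subsection{External rays}\label{rays}

Assume in this subsection that $J$ is connected, and put $J^-_+:=J^- \sm K^+$. The following facts are proved in \cite[Theorems 0.1, 0.2 and \S 2]{BS6}: \vs

\begin{enumerate}[leftmargin=*,label=\Roman*.]
\item $J^-_+$ has a unique lamination by Riemann surfaces, and $f$ permutes its leaves. In suitable holomorphic coordinates $(s,x)$ near any of its points, $J^-_+$ is a union of disjoint holomorphic graphs $x=h_\beta(s)$ over a disk, each contained in a leaf. \vs
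\item Each leaf $L$ has a conformal parametrization $\psi:\HH \to L$ with $G^+(\psi(\zeta))=\re \zeta$, unique up to a vertical translation of $\HH$. \vs
\end{enumerate}

The {\bit external rays} in $L$ are the curves $R(t)=\psi(t+ic)$, $t>0$, where $c \in \RR$. If $f^q(L)=L$, then $\psi^{-1} \circ f^q \circ \psi$ has the form $\zeta \mapsto d^q \zeta+ic_0$ with $c_0 \in \RR$. Hence a periodic leaf contains exactly one periodic ray $R$, and this ray satisfies
\begin{equation}\label{eq:ray}
f^q(R(t))=R(d^q t) \qquad \text{for all} \ t>0.
\end{equation}

\begin{lemma}\label{leaf}
The image of a holomorphic map $\phi$ from a connected Riemann surface into $J^-_+$ lies in a single leaf.
\end{lemma}

\begin{proof}
It is enough to show that the image lies locally in one of the graphs in (I). If not, some function $x \circ \phi-h_{\beta_0} \circ s \circ \phi$ has an isolated zero $z_0$. By S{\l}odkowski's theorem \cite{S}, the family of graphs extends to a holomorphic motion $\{h_\beta\}_{\beta \in \CC}$ of the plane. The extended graphs are disjoint and depend continuously on $\beta$, and those with $\beta$ near $\beta_0$ cover a neighborhood of $\phi(z_0)$. By Hurwitz's theorem each of the latter meets the image of $\phi$, so it is one of the original graphs. Thus $J^-$ has an interior point, which is impossible.
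\end{proof}

\subsection{Unstable sets}\label{unst}

For a fixed point $p$, let $W^u(p) \subset K^-$ be the set of points whose backward orbit converges to $p$.

\begin{theorem}\label{param}
Let $p$ be a fixed point of $f$ with multipliers $\lambda,\mu$, where $|\mu|<1$.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item If $|\lambda|>1$, then $W^u(p)$ is the image of an injective holomorphic map $\chi:\CC \to \CC^2$ with $\chi(\lambda w)=f(\chi(w))$.
\item If $\lambda=1$, then $W^u(p) \sm \{p\}$ is the union of a finite, non-zero number of curves $\chi(\CC)$, where each $\chi:\CC \to \CC^2$ is injective and holomorphic, $\chi(w+1)=f(\chi(w))$, and $\chi(w) \in K^+$ whenever $|\im w|$ exceeds some constant $H>0$.
\end{enumerate}
\end{theorem}

Part (i) is classical. The curves in (ii) go back to Ueda \cite{U}. For the statement as given, see \cite[Theorems A and F]{LRT}: backward orbits converging to $p$ eventually lie in a local center manifold, on which $f$ is conjugate to a parabolic germ of one variable by a homeomorphism that is holomorphic on the repelling petals. The maps $\chi$ are the inverse Fatou coordinates of these petals, extended by the functional equation. The last assertion holds because both ends of a repelling \'Ecalle cylinder lie in attracting petals \cite[\S 10]{M}. \vs

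We will also use the subharmonic Denjoy--Carleman--Ahlfors theorem \cite[Chapter 8]{H}: if $u \geq 0$ is continuous and subharmonic in $\CC$ and $u(z)=O(|z|^\rho)$ as $z \to \infty$ for some $\rho<\infty$, then $\{u>0\}$ has finitely many components.

\begin{lemma}\label{finite}
Suppose $J$ is connected and $p$ is a fixed point with $|\lambda|>1$ or $\lambda=1$. Then the number of leaves of $J^-_+$ which meet $W^u(p)$ is finite and non-zero.
\end{lemma}

\begin{proof}
Let $\chi$ be one of the maps in Theorem~\ref{param} and set $u:=G^+ \circ \chi$. By Liouville's theorem $\chi(\CC) \not\subset K$, so $u \not\equiv 0$. By Lemma~\ref{leaf}, it suffices to show that $\{u>0\}$ has finitely many components.

If $|\lambda|>1$, the relation $u(\lambda w)=d \, u(w)$ shows that $u$ has polynomial growth, and the Denjoy--Carleman--Ahlfors theorem applies. If $\lambda=1$, then $u$ is supported in the strip $|\im w| \leq H$ and $u(w+1)=d \, u(w)$, so $u(w)=O(d^{\re w})$. The substitution $z=e^{w/H}$ carries this strip bijectively onto a sector. Extended by zero outside the sector, $u$ becomes a continuous subharmonic function of $z \in \CC$ of polynomial growth, and the same theorem applies.
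\end{proof}

\subsection{Orbits near a fixed point}\label{local}

Let $p$ be a non-attracting fixed point, so that $|\lambda| \geq 1$ and $|\lambda \mu|=|b|<1$. Fix $\ve>0$ so small that the numbers $\Lambda:=|\lambda|+\ve$ and $M:=|\mu|+\ve$ satisfy
\begin{equation}\label{eq:LM}
M \leq |\lambda|-\ve \qquad \text{and} \qquad \Lambda M<1.
\end{equation}
Take affine coordinates $(x,y)$ centered at $p$ in which $Df(p)$ is the map $(x,y) \mapsto (\lambda x,\mu y)$, and let $\| \cdot \|$ be the maximum norm in these coordinates. A {\bit box} at $p$ is a bidisk $B=\{ \|(x,y)\| \leq \rho \}$ so small that $f-Df(p)$ is $\ve$-Lipschitz on $B$ in this norm. Then $f$ is $\Lambda$-Lipschitz on $B$. We write $\frac12 B$ for the concentric bidisk of radius $\rho/2$, and set
$$
W:=\{ P : f^{-i}(P) \in B \ \text{for all} \ i \geq 0 \}.
$$
The next lemma is a standard cone argument.

\begin{lemma}\label{cone}
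If $f^{-i}(P), f^{-i}(Q) \in B$ for $0 \leq i \leq n$, then
\begin{equation}\label{eq:cone}
|y(P)-y(Q)| \leq \max \{ |x(P)-x(Q)|, \ 2\rho M^n \}.
\end{equation}
In particular, $W$ is the graph of a $1$-Lipschitz function $y=\omega(x)$ on $x(W)$, with $\omega(0)=0$. If $h$ is a non-constant holomorphic map from a connected Riemann surface $U$ into $W$, then $x(h(U))$ is open and $\omega$ is holomorphic there.
\end{lemma}

\begin{proof}
Call a pair of points horizontal if its coordinate differences satisfy $|\Delta y| \leq |\Delta x|$. For a horizontal pair in $B$, the differences of the images satisfy $|\Delta x'| \geq (|\lambda|-\ve)|\Delta x|$ and $|\Delta y'| \leq M|\Delta x|$, so the image pair is horizontal by \eqref{eq:LM}. For any other pair in $B$ we have $|\Delta y'| \leq M |\Delta y|$. Thus, if the pair $P,Q$ is not horizontal, then neither are its first $n$ preimages, and $|y(P)-y(Q)| \leq 2\rho M^n$. This proves \eqref{eq:cone}, and letting $n \to \infty$ gives the graph property.

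For $h$ as in the statement, $y \circ h=\omega \circ x \circ h$. Hence $x \circ h$ is non-constant and open, and $\omega$ is holomorphic in a punctured neighborhood of each point of $x(h(U))$. The punctures are removable since $\omega$ is continuous.
\end{proof}

The following is Fatou's snail lemma, with its classical proof. A version for Fatou components of H\'enon maps appears in \cite{LP}.

\begin{lemma}\label{snail}
Let $\phi$ be a non-constant holomorphic map from a connected Riemann surface $S$ to $\CC^2$ such that $\phi(S)$ meets $f(\phi(S))$. If $f^{-n} \circ \phi \to p$ locally uniformly and $|\lambda|=1$, then $\lambda=1$.
\end{lemma}

\begin{proof}
Take a domain $U \Subset S$ such that $\phi(U)$ meets $f(\phi(U))$, and $N$ such that $f^{-n}(\phi(U)) \subset W$ for $n \geq N$. The open sets $x(f^{-n}(\phi(U)))$, $n \geq N$, are connected and each meets the next. Their union, with $0$ removed, is therefore a domain $V$. By Lemma~\ref{cone}, the formula $g(\zeta):=x(f^{-1}(\zeta,\omega(\zeta)))$ defines a univalent map $g:V \to V$ with
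$$
g^n \to 0 \qquad \text{and} \qquad g(\zeta)=\lambda^{-1} \zeta+O(|\zeta|^2).
$$
Fix $\zeta_0 \in V$. The functions $g^n/g^n(\zeta_0)$ are univalent, omit $0$, and take the value $1$ at $\zeta_0$, so they are locally bounded by Koebe's theorem. Any subsequential limit $\gamma$ satisfies $\gamma(\zeta_0)=1$ and $\gamma \circ g=\lambda^{-1} \gamma$. If $\lambda \neq 1$, then $\gamma$ is non-constant, hence univalent. As the numbers $\gamma(g^n(\zeta_0))=\lambda^{-n}$ have a subsequence tending to $\gamma(\zeta_0)$, the points $g^n(\zeta_0)$ then have a subsequence tending to $\zeta_0 \neq 0$, a contradiction.
\end{proof}

\subsection{Good disks and shadowing}\label{shad}

Let $\cY$ be a family of non-constant holomorphic maps $\DD_3 \to \CC^2$ which is compact under locally uniform convergence. Its members may have critical points, but we can always stay away from them at a bounded cost in radius.

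\begin{lemma}\label{good}
There are constants $\nu \geq 1$ and $0<\sigma \leq 1/4$ with the following property. For every $h \in \cY$ and every disk $D(c,r) \subset \DD_1$ with $r \leq 1/2$, there is a point $c^*$ such that $|c^*-c| \leq r/2$, $|h'(c^*)| \geq r^\nu$, and
$$
|h'(z)-h'(c^*)| \leq \tfrac14 |h'(c^*)| \qquad \text{for} \ z \in D(c^*,\sigma r).
$$
\end{lemma}

\begin{proof}
Write $h'(c+w)=\sum_{i \geq 0} a_i w^i$. By Cauchy's estimates, $|a_i| \leq C_0$ for a constant $C_0$ depending only on $\cY$. The open sets $\{(h,c): a_i \neq 0\}$ cover the compact space $\cY \times \ov{\DD}_1$, so there are $n \geq 0$ and $c_0>0$, depending only on $\cY$, with $\max_{i \leq n} |a_i| \geq c_0$.

Let $T(r)$ be the maximum of $|h'|$ on $\ov{D}(c,r)$. Since $|a_i| (r/2)^i \leq T(r/2)$ for all $i$, we have $T(r/2) \geq c_0 (r/2)^n$ and
$$
T(r) \leq \sum_{i \leq n} |a_i| r^i+C_0 r^n \leq C_1 T(r/2), \qquad C_1:=2^{n+1}+2^n C_0/c_0.
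$$
Choose $c^* \in \ov{D}(c,r/2)$ with $|h'(c^*)|=T(r/2)$. On $D(c^*,r/4)$ we have $|h''| \leq 4T(r)/r \leq 4C_1 |h'(c^*)|/r$. So we can take $\sigma:=1/(16C_1)$, and any $\nu \geq 1$ such that $r^\nu \leq c_0(r/2)^n$ for all $r \leq 1/2$.
\end{proof}

Fix these constants. Put $\tau:=\sigma/4$, and choose $\ell>\nu$ such that
\begin{equation}\label{eq:ell}
r^\ell \leq \sigma r^{2\nu+1}/16 \qquad \text{for all} \ 0<r \leq 1/2.
\end{equation}
We will use three notions, for a map $g \in \cY$. \vs

\begin{enumerate}[leftmargin=*,label=$\bullet$]
\item A disk $D(c,r) \subset \DD_1$ with $r \leq 1/2$ is {\bit good} for $g$ if $|g'(c)| \geq r^\nu$ and $|g'-g'(c)| \leq \frac14 |g'(c)|$ on $D(c,r)$. Thus, in Lemma~\ref{good}, every disk centered at $c^*$ of radius at most $\sigma r$ is good for $h$. \vs
\item The map $g$ is {\bit $\delta$-shadowed} on a good disk $D(c,r)$ if there is a holomorphic map $e:D(c,r) \to \CC^2$ with values in $K$ such that
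$$
|g'(c)| \cdot |e(z)-g(z)| \leq \delta \qquad \text{for all} \ z \in D(c,r).
$$
The factor $|g'(c)|$ makes $\delta$ behave like an area, which is what the Jacobian contracts. \vs
\item A number $A \geq 1$ is an {\bit expansion bound} for $f^m$ along $g$ if
$$
|f^m(P)-f^m(g(z))| \leq A \, |P-g(z)|
$$
whenever $z \in \DD_1$ and $|P-g(z)| \leq 1/A$. \vs
\end{enumerate}

The point of the next lemma is that $A$ enters the hypothesis only to the first power, and does not enter the conclusion at all.

\begin{lemma}\label{step}
Suppose $g$ and $h:=f^m \circ g$ belong to $\cY$, and let $A$ be an expansion bound for $f^m$ along $g$. If $g$ is $\delta$-shadowed on a good disk of radius $r$, and if $A\delta \leq r^\ell$, then $h$ is $3|b|^m \delta$-shadowed on a good disk of radius $\tau r$.
\end{lemma}

\begin{proof}
Let $D(c,r)$ be the given disk and $e$ the shadowing map. Apply Lemma~\ref{good} to $h$ and $D(c,r)$ to obtain $c^*$. Put
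$$
v:=|g'(c)|, \qquad v^*:=|h'(c^*)|, \qquad D^*:=D(c^*,\sigma r) \subset D(c,3r/4).
$$
Since $v,v^* \geq r^\nu$, the hypothesis and \eqref{eq:ell} give
\begin{equation}\label{eq:three}
\frac{\delta}{v} \leq \frac{1}{A}, \qquad \frac{4\delta}{vr} \leq \frac{v}{4}, \qquad \frac{A\delta}{vv^*} \leq \frac{\sigma r}{16}.
\end{equation}
For $z \in D(c,r)$ and $0 \leq t \leq 1$ define
$$
F(z,t):=f^m \big( g(z)+t(e(z)-g(z)) \big).
$$
On $D^*$ we have $|g'| \leq 5v/4$ and, by Cauchy's estimate and \eqref{eq:three}, $|e'-g'| \leq v/4$. Therefore
\begin{equation}\label{eq:area}
|\det(F_z,F_t)|=|b|^m \, \big| \det \big( g'+t(e'-g'), \, e-g \big) \big| \leq \tfrac32 |b|^m \delta \qquad \text{on} \ D^*.
\end{equation}

Write $F=(\xi,\eta)$ in unitary coordinates in which $h'(c^*)=(v^*,0)$, and set $u_t:=\xi(\cdot,t)/v^*$. Then $|u_0'-1| \leq 1/4$ on $D^*$. The expansion bound and \eqref{eq:three} show that
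\begin{equation}\label{eq:close}
|u_t-u_0| \leq \sigma r/16 \qquad \text{on} \ D(c,r).
\end{equation}
By Cauchy's estimate, $|u_t'-u_0'| \leq \sigma/4$ on $D^*$. Hence
\begin{equation}\label{eq:low}
|\xi_z| \geq v^*/2 \qquad \text{on} \ D^*.
\end{equation}

Now let $z \in D(c^*,\tau r)$. For $Z \in D^*$ we have $|u_0(Z)-u_0(z)| \geq \frac34 |Z-z|$, and on the circle $|Z-c^*|=\sigma r/2$ this is at least $3\sigma r/16$. By \eqref{eq:close} and Rouch\'e's theorem, the equation $u_t(Z)=u_0(z)$ has a unique solution $Z=Z(z,t)$ inside this circle. By the implicit function theorem the solution is holomorphic in $z$ and smooth in $t$, and $Z(z,0)=z$. The path $t \mapsto F(Z(z,t),t)$ joins $h(z)$ to the point
$$
e^*(z):=f^m \big( e(Z(z,1)) \big) \in K,
$$
which depends holomorphically on $z$. The coordinate $\xi$ is constant along this path, so $Z_t=-\xi_t/\xi_z$. By \eqref{eq:area} and \eqref{eq:low}, the speed of the path is
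$$
|\eta_z Z_t+\eta_t|=\frac{|\xi_z \eta_t-\xi_t \eta_z|}{|\xi_z|} \leq \frac{3|b|^m \delta}{v^*}.
$$
Thus $v^* |e^*-h| \leq 3|b|^m \delta$ on $D(c^*,\tau r)$, which is a good disk for $h$.
\end{proof}

\section{The Proof}\label{sec:proof}

We first prove Theorem~\ref{curves}. Replacing $f$ by $f^q$, we may assume $q=1$. Choose $a,a' \in S$ with $\phi(a')=f(\phi(a))$. Note that $\phi$ is non-constant, since fixed points belong to $K$. The maps
$$
\phi_n:=f^{-n} \circ \phi \qquad (n \geq 0)
$$
are locally uniformly bounded. By a {\bit limit map} we mean a locally uniform limit of $\phi_n$ along a sequence $n \to \infty$. The limit maps are locally uniformly bounded and are permuted by $f$, so they take values in $K$. Every limit map $h$ satisfies $h(a')=f(h(a))$. Hence the values of the constant limit maps form a finite, possibly empty, set $\cP$ of fixed points. No $p \in \cP$ is attracting, for otherwise $\phi=f^n \circ \phi_n$ would be identically $p$. \vs

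Our main task is to show that all limit maps are constant. {\it Suppose, to the contrary, that some limit map is non-constant.} Since $K$ is closed and $\phi(S) \not\subset K$, there is a closed coordinate disk in $S$, which we identify with $\ov{\DD}_3$, such that
\begin{equation}\label{eq:out}
\phi(\ov{\DD}_3) \cap K=\emptyset.
\end{equation}
For each $p \in \cP$ choose a box $B_p$, with associated data $\Lambda_p, M_p, W_p$ as in \S \ref{local}. Take the boxes so small that $f(B_p) \cap B_{p'}=\emptyset$ whenever $p \neq p'$. By \eqref{eq:LM} there is an $\alpha>0$ such that
\begin{equation}\label{eq:alpha}
M_p \leq \Lambda_p^{-1-\alpha} \qquad \text{for all} \ p \in \cP.
\end{equation}

There are $\ve_0>0$ and $N$ such that, whenever $n \geq N$ and $\diam \phi_n(\DD_2)<\ve_0$, the set $\phi_n(\DD_2)$ lies in $\frac12 B_p$ for some $p \in \cP$. Indeed, a sequence of exceptions with $n \to \infty$ and diameters tending to $0$ would subconverge to a limit map which is constant on $\DD_2$, hence on $S$, and whose value is not in $\cP$. Call $n \geq N$ {\bit small} if $\diam \phi_n(\DD_2)<\ve_0$ and {\bit large} otherwise. Consecutive small times belong to the same point $p$, by the choice of the boxes. Since there is a non-constant limit map, we can decrease $\ve_0$ so that infinitely many times are large. \vs

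Let $\cY$ be the closure of the family $\{ \phi_n|_{\DD_3} : n \ \text{large} \}$. It is compact and consists of non-constant maps, so \S \ref{shad} provides constants $\nu,\sigma,\tau,\ell$. Choose $s>\ell$, and then an integer $m_0 \geq 1$, such that
\begin{equation}\label{eq:sm}
(s-\ell)(1+\alpha) \geq s \qquad \text{and} \qquad 3|b|^{m_0} \leq \tau^s.
\end{equation}
Let $n_0$ be any large time and, inductively, let $n_{j+1}$ be the first large time which is at least $n_j+m_0$. Put
$$
w_j:=n_{j+1}-n_j-m_0 \geq 0.
$$
If $w_j \geq 1$, the $w_j$ times $n_j+m_0, \ldots, n_{j+1}-1$ are small and belong to a single point $p_j \in \cP$. In that case set $\Gamma_j:=\Lambda_{p_j}^{w_j}$, and if $w_j=0$ set $\Gamma_j:=1$. Thus, on its way forward from $\phi_{n_{j+1}}$ to $\phi_{n_j}$, the disk spends $w_j$ steps near $p_j$ and then takes $m_0$ further steps. The next lemma says that such a passage expands distances by at most about $\Gamma_j$, but leaves the disk much closer to $K$ than $1/\Gamma_j$.

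\begin{lemma}\label{passage}
There is a constant $C \geq 1$ such that, for every $j \geq 0$,
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item $C\Gamma_j$ is an expansion bound for $f^{n_{j+1}-n_j}$ along $\phi_{n_{j+1}}$;
\item there is a holomorphic map $e:\DD_1 \to \CC^2$ with values in $K$ such that $|e-\phi_{n_j}| \leq C\Gamma_j^{-1-\alpha}$ on $\DD_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $\phi_n(\DD_3)$ are uniformly bounded, $f$ and $f^{m_0}$ are Lipschitz on bounded sets, and the finitely many norms $\| \cdot \|$ are comparable to the Euclidean one. \vs

(i) This is clear if $w_j=0$. Otherwise let $B,\rho,\Lambda$ be the data at $p_j$, let $Q \in \phi_{n_{j+1}}(\DD_1)$, and let $t:=|P-Q| \leq 1/(C\Gamma_j)$. Then $\|f(P)-f(Q)\| \leq C_2 t$ for a uniform constant $C_2$. Take $C$ so large that $C_2/C \leq \rho/2$ for all the boxes. Since $f^i(Q) \in \frac12 B$ for $1 \leq i \leq w_j$, induction on $i$ gives
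$$
\|f^i(P)-f^i(Q)\| \leq C_2 \Lambda^{i-1} t \leq \rho/2 \quad \text{and} \quad f^i(P) \in B \qquad (1 \leq i \leq w_j).
$$
The remaining $m_0$ steps cost a bounded factor. \vs

(ii) Put $g_j:=\phi_{n_j+m_0}$. If $w_j \geq 1$, then
\begin{equation}\label{eq:stay}
f^{-i}(g_j(\DD_2)) \subset B_{p_j} \qquad \text{for} \ 0 \leq i \leq w_j-1.
\end{equation}
We claim that there is a $w_* \geq 1$ such that, whenever $w_j \geq w_*$, some non-constant limit map $h$ satisfies
\begin{equation}\label{eq:cover}
h(\DD_2) \subset W_{p_j} \qquad \text{and} \qquad x(g_j(\DD_1)) \subset x(h(\DD_2))
\end{equation}
in the coordinates at $p_j$. Suppose this fails along a sequence of indices $j$ with $w_j \to \infty$. Then $j \to \infty$, and after passing to a subsequence we may assume that $p_j=p$ is constant and that $g_j$ converges to a limit map $h$. The map $f^{m_0} \circ h=\lim \phi_{n_j}$ belongs to $\cY$, so $h$ is non-constant. By \eqref{eq:stay}, $h(\DD_2) \subset W_p$. By Lemma~\ref{cone}, $x(h(\DD_2))$ is an open neighborhood of the compact set $x(h(\ov{\DD}_1))$, so it contains $x(g_j(\DD_1))$ for all sufficiently large $j$ in our sequence. This contradiction proves the claim.

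If $w_j<w_*$, then $\Gamma_j$ is uniformly bounded and any constant map $e$ with value in $K$ will do, provided $C$ is large. If $w_j \geq w_*$, take $h$ as in \eqref{eq:cover} and slide $g_j$ vertically onto $h(\DD_2)$; that is, define
$$
e_0:=(x \circ g_j, \ \omega \circ x \circ g_j) \qquad \text{on} \ \DD_1.
$$
By Lemma~\ref{cone}, $e_0$ is holomorphic and takes values in $h(\DD_2) \subset K \cap W_{p_j}$. The points $e_0(z)$ and $g_j(z)$ have the same $x$-coordinate, so \eqref{eq:cone}, \eqref{eq:stay} and \eqref{eq:alpha} give
$$
\|e_0-g_j\| \leq 2\rho \, M_{p_j}^{w_j-1} \leq 2\rho \, M_{p_j}^{-1} \, \Gamma_j^{-1-\alpha}.
$$
The map $e:=f^{m_0} \circ e_0$ has the required property.
\end{proof}

Let $C'$ be an upper bound for $|h'|$ on $\DD_1$, valid for all $h \in \cY$, and let $\kappa>0$ be any number so small that
\begin{equation}\label{eq:kappa}
C' \, C^{2+\alpha} \, \kappa^\alpha \leq \tau^s.
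\end{equation}

\begin{lemma}\label{descent}
If $\phi_{n_{j+1}}$ is $\kappa r^s$-shadowed on a good disk of radius $r$, then $\phi_{n_j}$ is $\kappa (\tau r)^s$-shadowed on a good disk of radius $\tau r$.
\end{lemma}

\begin{proof}
First suppose $C\Gamma_j \, \kappa r^s \leq r^\ell$. By Lemma~\ref{passage}(i) we may apply Lemma~\ref{step} with $m=n_{j+1}-n_j \geq m_0$. The conclusion follows since $3|b|^m \leq \tau^s$ by \eqref{eq:sm}.

Otherwise $\Gamma_j^{-1}<C\kappa r^{s-\ell}$. In this case we discard the old shadowing map and use the map $e$ of Lemma~\ref{passage}(ii) instead. By Lemma~\ref{good}, $\phi_{n_j}$ has a good disk $D(c,\tau r)$. On this disk, by \eqref{eq:sm} and \eqref{eq:kappa},
$$
|\phi_{n_j}'(c)| \cdot |e-\phi_{n_j}| \leq C' C \, (C\kappa r^{s-\ell})^{1+\alpha} \leq C' C^{2+\alpha} \kappa^{1+\alpha} r^s \leq \kappa (\tau r)^s,
$$
as required.
\end{proof}

We can now reach a contradiction. By Lemma~\ref{good}, every map in $\cY$ has a good disk of radius $r_0:=\sigma/2$. A subsequence of $\{\phi_{n_j}\}$ converges uniformly on $\DD_1$ to a limit map, whose values lie in $K$. Hence, for some $j$, the map $\phi_{n_j}$ is $\kappa r_0^s$-shadowed on a good disk of radius $r_0$. Applying Lemma~\ref{descent} $j$ times, we find that $\phi_{n_0}$ is $\kappa r^s$-shadowed on a good disk $D(c,r)$ with $r=\tau^j r_0$. Since $|\phi_{n_0}'(c)| \geq r^\nu$ and $s>\nu$, it follows that
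$$
\dist \big( \phi_{n_0}(\ov{\DD}_1), K \big) \leq \kappa r^{s-\nu} \leq \kappa.
$$
Here $n_0$ is fixed while $\kappa$ can be taken arbitrarily small. So the compact set $\phi_{n_0}(\ov{\DD}_1)$ meets $K$. As $K$ is invariant, this contradicts \eqref{eq:out}. \vs

Thus all limit maps are constant. In particular,
$$
\phi_n(a)-\phi_{n-1}(a)=\phi_n(a)-\phi_n(a') \to 0,
$$
so the bounded sequence $\{\phi_n(a)\}$ has a connected accumulation set. This set is the finite set $\cP$, which therefore consists of one point $p$. Hence $\phi_n \to p$ locally uniformly. We have seen that $p$ is not attracting, so by Lemma~\ref{snail} it is a saddle or has multiplier $1$. This proves Theorem~\ref{curves}. \vs

It remains to deduce the Main Theorem. Let $J$ be connected and let $R$ be a ray with $f^q(R)=R$. Its leaf $L$ satisfies $f^q(L)=L$, so Theorem~\ref{curves} applies to the parametrization $\psi:\HH \to L \subset K^- \sm K$. It shows that $f^{-qn} \circ \psi$ converges locally uniformly to a saddle or semi-parabolic periodic point $p$. By \eqref{eq:ray},
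$$
R(d^{-qn} t)=f^{-qn}(R(t)) \to p \qquad \text{uniformly for} \ 1 \leq t \leq d^q.
$$
So $R$ lands at $p$, which proves (i). \vs

For (ii), let $p$ be a saddle or semi-parabolic periodic point. Passing to an iterate, we may assume that $p$ is fixed and that $|\lambda|>1$ or $\lambda=1$. By Lemma~\ref{finite}, the leaves which meet $W^u(p)$ form a finite non-empty collection. They are permuted by $f$, so each is periodic and contains exactly one periodic ray. By the previous paragraph, all points of such a leaf converge under $f^{-qn}$ to the landing point of that ray, where $q$ is the period of the leaf. Since the leaf meets $W^u(p)$, the landing point is $p$. Conversely, a periodic ray which lands at $p$ lies in $W^u(p)$ by \eqref{eq:ray}, so it is one of these finitely many rays. \qed

\begin{thebibliography}{LRT}

\bibitem[BS1]{BS1} E. Bedford and J. Smillie, {\it Polynomial diffeomorphisms of $\CC^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. {\bf 103} (1991), 69--99.

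\bibitem[BS6]{BS6} E. Bedford and J. Smillie, {\it Polynomial diffeomorphisms of $\CC^2$. VI. Connectivity of $J$}, Ann. of Math. {\bf 148} (1998), 695--735. Numbering as in arXiv:math/9612203.

\bibitem[BS7]{BS7} E. Bedford and J. Smillie, {\it Polynomial diffeomorphisms of $\CC^2$. VII. Hyperbolicity and external rays}, Ann. Sci. \'Ecole Norm. Sup. {\bf 32} (1999), 455--497.

\bibitem[DH]{DH} A. Douady and J. H. Hubbard, {\it \'Etude dynamique des polyn\^omes complexes}, Publ. Math. d'Orsay, 1984--85.

\bibitem[D]{D} R. Dujardin, {\it Some remarks on the connectivity of Julia sets for 2-dimensional diffeomorphisms}, arXiv:math/0412162.

\bibitem[DL]{DL} R. Dujardin and M. Lyubich, {\it Structure of hyperbolic polynomial automorphisms of $\CC^2$ with disconnected Julia sets}, arXiv:2309.14135.

\bibitem[EL]{EL} A. Eremenko and G. Levin, {\it Periodic points of polynomials}, Ukrainian Math. J. {\bf 41} (1989), 1258--1262.

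\bibitem[FM]{FM} S. Friedland and J. Milnor, {\it Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems {\bf 9} (1989), 67--99.

\bibitem[H]{H} W. K. Hayman, {\it Subharmonic Functions, Vol. 2}, Academic Press, 1989.

\bibitem[HO]{HO} J. H. Hubbard and R. Oberste-Vorth, {\it H\'enon mappings in the complex domain I: the global topology of dynamical space}, Publ. Math. IH\'ES {\bf 79} (1994), 5--46.

\bibitem[J]{J} T. Jin, {\it Dynamics of polynomial automorphisms of $\CC^2$: stable and unstable manifolds}, RIMS K\^oky\^uroku {\bf 1153} (2000).

\bibitem[K]{K} R. Krikorian, {\it Existence of exotic rotation domains and Herman rings for quadratic H\'enon maps}, arXiv:2511.01044.

\bibitem[LP]{LP} M. Lyubich and H. Peters, {\it Classification of invariant Fatou components for dissipative H\'enon maps}, Geom. Funct. Anal. {\bf 24} (2014), 887--915.

\bibitem[LRT]{LRT} M. Lyubich, R. Radu and R. Tanase, {\it Hedgehogs in higher dimensions and their applications}, Ast\'erisque {\bf 416} (2020). Numbering as in arXiv:1611.09840.

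\bibitem[M]{M} J. Milnor, {\it Dynamics in One Complex Variable}, 3rd ed., Princeton University Press, 2006.

\bibitem[RT]{RT} R. Radu and R. Tanase, {\it A structure theorem for semi-parabolic H\'enon maps}, arXiv:1411.3824.

\bibitem[S]{S} Z. S{\l}odkowski, {\it Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. {\bf 111} (1991), 347--355.

\bibitem[U]{U} T. Ueda, {\it Local structure of analytic transformations of two complex variables, II}, J. Math. Kyoto Univ. {\bf 31} (1991), 695--711.

\end{thebibliography}

\end{document}
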